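\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\title{Higher-order Eisenstein series, the fourth moment of modular symbols\\ and heights on modular Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\T{{\mathbf T}}
\def\G{{\Gamma}}
\def\g{{\gamma}}
\def\D{{\mathcal D}}
\def\En{{\mathcal E}}
\def\hh{{\widehat h}}
\def\Re{\mathrm{Re}}
\def\Im{\mathrm{Im}}
\def\Sym{\operatorname{Sym}}
\def\dv{\operatorname{div}}
\def\ca{{\mathfrak a}}
\def\s#1#2{\langle \,#1 , #2 \,\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\begin{document}
\maketitle

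\begin{abstract}\noindent
The modular symbols of a weight two newform $f$ are asymptotically Gaussian. The first deviation from the Gaussian fourth moment is governed by the pole at $s=1$ of the higher-order Eisenstein series $E^{2,2}$. For squarefree level $N$ we prove an exact formula, of Gross--Zagier type, for this deviation. Its global term is the N\'eron--Tate height of the Chow--Heegner point of $f$ on $J_0(N)$. Its local term at a prime $p\mid N$ is the excess kurtosis of $f$ viewed as a function on the supersingular points modulo $p$. The statistics of modular symbols therefore detect rational points of infinite order. We also evaluate a Kronecker limit function of $E^{1,1}$ at Heegner points in terms of heights.
\end{abstract}

\section{Introduction}

Let $N$ be squarefree and let $f=\sum a_ne^{2\pi inz}$ be a normalized newform of weight 2 for $\G=\G_0(N)$. Put
$$
F(z)=\int_{i\infty}^z f(w)\,dw,\qquad \s{\g}{f}=F(\g z)-F(z).
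$$
For $\Re(s)>1$, the higher-order Eisenstein series at the cusp $\infty$ and their automorphic companions are
\begin{align*}
E^{m,n}(z,s)&=\sum_{\g\in\G_\infty\backslash\G}\s{\g}{f}^m\,\overline{\s{\g}{f}}^{\,n}\,\Im(\g z)^s,\\
Q^{m,n}(z,s)&=\sum_{\g\in\G_\infty\backslash\G}F(\g z)^m\,\overline{F(\g z)}^{\,n}\,\Im(\g z)^s.
\end{align*}
We write $E=E^{0,0}$. Jorgenson and O'Sullivan \cite{JO} proved the convergence, continuation and functional equations of these series.

\vskip .10in
Goldfeld \cite{Go1}, \cite{Go2} introduced such series in the hope that the distribution of modular symbols would carry Diophantine information. The same hope lies behind the conjectures of Mazur and Rubin \cite{MR}. The distribution itself is now well understood. Petridis and Risager proved that it is Gaussian \cite{PR1}, and expressed the slope and the constant term of the variance through $L(\Sym^2f,s)$ and its derivative \cite{PR2}. Nordentoft \cite{No} obtained asymptotic formulas for all the even moments, and Kim and Lee \cite{KL} have recently proved the Gaussian law for individual denominators.

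\vskip .10in
In this article we show that the Mordell--Weil group enters at the next order. We prove that the second term of the fourth moment computes the N\'eron--Tate height of a canonical point $P_f\in J_0(N)(\Q)\otimes\R$. This is the Chow--Heegner point studied in \cite{DRS} and \cite{DDLR}. As an example, the regulator of the rank one curve of conductor 37 is determined by the moments of the modular symbols of the rank zero curve of that conductor.

\vskip .10in
Two ideas in the proof come from earlier work. The first is to follow the lowest eigenvalue of the Laplacian as a character varies. It is due to Phillips and Sarnak \cite{PS} and was applied to modular symbols in \cite{PR1}; for higher terms on compact surfaces compare \cite{Ko}. The second is to combine the Hodge index theorem with the Manin--Drinfeld theorem and the value of a Green function at two cusps. Abbes and Ullmo \cite{AU} and Michel and Ullmo \cite{MU} did this for the Arakelov measure, which is an average over all forms, in their work on the dualizing sheaf of $X_0(N)$. We use the measure of a single form. The self-intersection that was the unknown in their work then vanishes, and what remains is an identity between a height and a fourth moment.

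\vskip .10in
Goldfeld's ultimate goal was Szpiro's conjecture, and we make no progress on it. Our formula does not involve the size of the period lattice of $f$.

\section{Statement of results}

Let $X=X_0(N)$ and $J=J_0(N)$. Put $\psi=\prod_{p\mid N}(p+1)$, so that $X(\C)$ has volume $V=\pi\psi/3$ for $d\mu=dx\,dy/y^2$. Set
$$
\|f\|^2=\int_{X(\C)}y^2|f|^2\,d\mu,\qquad b=\frac{4\|f\|^2}{V}.
$$
If $\g\infty=a/c$ then $\s{\g}{f}=\int_{i\infty}^{a/c}f(w)\,dw$. Let $M_{2n}(T)$ be the mean of $|\int_{i\infty}^{a/c}f(w)\,dw|^{2n}$ over the reduced fractions $a/c\in[0,1)$ with $N\mid c$ and $0<c\leqslant T$. For a complex Gaussian variable the ratio $M_4/M_2^2$ would be 2.

\begin{prop}\label{kurt}
There is a constant $\kappa_\infty>-2$, depending on $f$, such that as $T\to\infty$
$$
\frac{M_4(T)}{M_2(T)^2}=2+\frac{\kappa_\infty}{\log T}+O_f\Bigl(\frac1{\log^2T}\Bigr).
$$
\end{prop}

There is a similar invariant at each prime $p\mid N$. Let $S_p$ be the set of supersingular points of $X_0(N/p)$ in characteristic $p$. For $e\in S_p$ put $w_e=|\mathrm{Aut}(e)|/2$, and let $\mathbb E$ denote the mean on $S_p$ with weights proportional to $1/w_e$. By the Eichler--Jacquet--Langlands correspondence there is a nonzero real function $\varphi_p$ on $S_p$, unique up to a scalar, such that
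\begin{equation}\label{brandt}
\sum_{C}\varphi_p(e/C)=a_r\,\varphi_p(e)
\end{equation}
for all primes $r\nmid N$. Here $C$ runs over the subgroups of order $r$. The function $\varphi_p$ has mean zero, and its excess kurtosis is
$$
\kappa_p=\frac{\mathbb E(\varphi_p^4)}{\mathbb E(\varphi_p^2)^2}-3.
$$

Next we define the point. Embed $X$ in $J$ by $x\mapsto[x]=(x)-(\infty)$. Let $(\ ,\ )$ be the N\'eron--Tate pairing on $J(\overline\Q)\otimes\R$, normalized so that $\hh(P)=(P,P)$ is the absolute canonical height for twice the theta divisor. Let $\T$ be the algebra generated by the Hecke operators of index prime to $N$, and let $e_f\in\T\otimes\R$ be the idempotent of $f$. In section \ref{bundle} we recall the symmetric class $\mathcal L\in\mathrm{Pic}(J)\otimes\R$ whose canonical height is $\hh(e_fP)/2$. Its restriction $L$ to $X$ has degree one, and we put
$$
P_f=L-(\infty)\in J(\Q)\otimes\R.
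$$
If $f$ belongs to an elliptic curve, with parametrization $\pi_f$ sending $\infty$ to the origin $O$, this is simply
\begin{equation}\label{ell}
P_f=\frac{\pi_f^*(O)}{\deg\pi_f}-(\infty).
\end{equation}

Finally, normalize $L(\Sym^2f,s)$ to converge absolutely for $\Re(s)>2$, with Euler factor $(1-p^{-s})^{-1}$ at $p\mid N$. With $\gamma_0$ denoting Euler's constant, put
$$
\ell_f=\frac{L'}{L}(\Sym^2f,2)-\frac{\zeta'}{\zeta}(2)-\gamma_0-\log2\pi.
$$
Our main result is the following.

\begin{theorem}\label{main}
For every newform $f$ of weight $2$ on $\G_0(N)$ with $N$ squarefree,
\begin{equation}\label{formula}
\psi\,\hh(P_f)+3\kappa_\infty+\sum_{p\mid N}\frac{p+1}{p-1}\,\kappa_p\log p
=12\,\ell_f+6\sum_{p\mid N}\frac{p^2-3}{p^2-1}\log p.
\end{equation}
\end{theorem}

Since the height is positive definite, Theorem \ref{main} turns a Diophantine question into a question about moments.

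\begin{cor}\label{cor}
We have
$$
\kappa_\infty\leqslant4\ell_f+\sum_{p\mid N}\Bigl(2\,\frac{p^2-3}{p^2-1}-\frac{p+1}{p-1}\cdot\frac{\kappa_p}{3}\Bigr)\log p,
$$
with equality if and only if $P_f=0$. In particular, if the inequality is strict then $J_0(N)(\Q)$ is infinite. We also have $\psi\,\hh(P_f)<12\ell_f+9\log N+6$.
\end{cor}

The same method applies to Kronecker limit formulas, which were the first application proposed in \cite{JO}; see \cite{JOS} for the resulting Dedekind symbols. Define
$$
k_f(z)=2\pi\lim_{s\to1}\Bigl(E(z,s)-\frac{s-1}{b}\,Q^{1,1}(z,s)\Bigr).
$$
The next result may be viewed as a higher-order Chowla--Selberg formula.

\begin{theorem}\label{cm}
The limit $k_f$ exists and extends continuously to $X(\C)\setminus\{\infty\}$. Let $x\in X(H)$ be a Heegner point for the maximal order of an imaginary quadratic field in which every $p\mid N$ splits, where $H$ is the Hilbert class field. Then
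$$
\frac1{[H:\Q]}\sum_{\sigma:H\to\C}k_f(\sigma x)-k_f(0)
=\frac12\,\hh\bigl(e_f[x]\bigr)+\bigl([x],P_f\bigr)-\frac3\psi\sum_{p\mid N}\frac{p+1}{p-1}\log p.
$$
\end{theorem}

By \cite{GZ}, the first term on the right is an explicit multiple of the sum of $L'(f,\chi,1)$ over the class group characters $\chi$.

\section{Some preliminary results}

\subsection{Green functions and intersections}\label{green}

For $p\leqslant\infty$ let $X_p$ be the analytic curve over $\C_p$. Thus $X_\infty=X(\C)$, and $X_p$ is the Berkovich curve when $p$ is finite, with $|p|_p=1/p$. Let $\D$ be the measure-valued Laplacian on $X_p$, normalized by $\D(-\log|h|)=\dv h$; see \cite{Th}, \cite{CL}. On $X_\infty$ we have
$$
\D u=\frac1{2\pi}\,\Delta u\,d\mu,\qquad\Delta=-y^2(\partial_x^2+\partial_y^2).
$$
If $p$ is finite and $u$ factors through the retraction to a skeleton, then $\D u$ is $-u''$ times arc length on the edges. Its mass at a vertex is minus the sum of the outgoing slopes. The curvature of a metrized line bundle is $\dv(h)-\D(-\log\|h\|)$, for any nonzero meromorphic section $h$.

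\vskip .10in
Below we define a probability measure $\nu_p$ on each $X_p$. It is smooth for $p=\infty$ and is supported on the skeleton of a semistable model for finite $p$. Its Green function is the unique symmetric function $g_p$ with
$$
\D g_p(x,\cdot)=\delta_x-\nu_p,\qquad\int g_p(x,\cdot)\,d\nu_p=0.
$$
For distinct points $x,y\in X(K)$, with $K$ a number field, put
$$
\mathfrak g(x,y)=\sum_{p\leqslant\infty}\frac1{[K:\Q]}\sum_{\sigma:K\to\C_p}g_p(\sigma x,\sigma y).
$$
Let $\overline{\mathcal O}(x)$ denote $\mathcal O(x)$ with the metrics $\|1\|_p=\exp(-g_p(x,\cdot))$. Its curvatures are the $\nu_p$.

\vskip .10in
We use Zhang's intersection numbers $(\overline L_0\cdots\overline L_d\mid Y)$ of integrable adelic line bundles on a projective variety $Y$ of dimension $d$. They are divided by the degree of the ground field and extended multilinearly to real coefficients. We need the following facts from \cite{Zh1}, \cite{Zh2}, \cite{CT}.

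\begin{enumerate}
\item For $Y$ over $\Q$ and a nonzero section $h$ of $L_0$,
$$
(\overline L_0\cdots\overline L_d\mid Y)=(\overline L_1\cdots\overline L_d\mid\dv h)-\sum_{p\leqslant\infty}\int_{Y_p}\log\|h\|_p\;c_1(\overline L_1)\cdots c_1(\overline L_d).
$$
Over a number field one averages over the embeddings. Each measure on the right has total mass $L_1\cdots L_d\cdot Y$, and is positive if the metrics are semipositive.

\item The canonical metrics of ample symmetric bundles on an abelian variety are semipositive. Their intersection numbers on any subvariety are nonnegative.

\item (Faltings--Hriljac.) If $\overline A$ and $\overline B$ on $X$ have zero curvature at every place, then $\overline A\cdot\overline B=-(A,B)$.

\item Let $p$ be finite, and let $x,y$ reduce to distinct smooth points of the model. Then $g_p(x,y)$ is the value of the Green function of $\nu_p$ on the skeleton at the two corresponding vertices.
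\end{enumerate}

\subsection{The line bundle of a newform}\label{bundle}

Identify $J$ with its dual by the principal polarization, and let $\mathcal P$ be the Poincar\'e bundle. Every $t\in\T$ is fixed by the Rosati involution. The bundle $\mathcal L_t=(1,t)^*\mathcal P$ is symmetric and has canonical height $(P,tP)$. It is ample when $t$ is totally positive, and its degree on $X$ is twice the trace of $t$ on $S_2(\G)$. Give it the canonical adelic metric, extend $t\mapsto\overline{\mathcal L}_t$ linearly to $\T\otimes\R$, and put
$$
\overline{\mathcal L}=\tfrac12\,\overline{\mathcal L}_{e_f},\qquad\overline L=\overline{\mathcal L}\,|_X.
$$
Since $f$ is new, $e_f$ projects $S_2(\G)$ onto $\C f$. Hence $\deg L=1$, and the Hermitian form of $\mathcal L$ has rank one.

\vskip .10in
We let $\nu_p$ be the curvature of $\overline L$ on $X_p$. At infinity,
$$
\nu_\infty=\frac{\rho\,d\mu}{V},\qquad\rho=\frac{V\,y^2|f|^2}{\|f\|^2}.
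$$
For $p\nmid N$ the canonical metrics come from the abelian scheme extending $J$. So $\nu_p$ is the point mass at the single vertex of the smooth model, and (iv) gives
\begin{equation}\label{good}
g_p(x,y)=0\quad\text{if $p\nmid N$ and $x,y$ have distinct reductions.}
\end{equation}
The measures for $p\mid N$ are found in Lemma \ref{measure}. The next result is proved in Appendix \ref{app}.

\begin{prop}\label{zero}
We have $\overline L\cdot\overline L=0$.
\end{prop}

\section{The poles at $s=1$}

\subsection{The lowest eigenvalue}

Zero is a simple isolated eigenvalue of $\Delta$ on $L^2(X_\infty,d\mu)$, and $\rho$ has mean one. So there is a unique $U\in L^2$ with
$$
\Delta U=\rho-1,\qquad\int U\,d\mu=0.
$$
Put
$$
\En=\frac1V\int U\rho\,d\mu=\frac1V\int|\nabla U|^2\,d\mu>0.
$$
For $\theta\in\C$ let $\vartheta=\theta F+\overline{\theta F}$. This function is harmonic, $d\vartheta$ is $\G$-invariant, and $|\nabla\vartheta|^2=4|\theta|^2y^2|f|^2=b|\theta|^2\rho$. Therefore
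$$
\Delta_\theta u:=e^{i\vartheta}\Delta(e^{-i\vartheta}u)=\Delta u+2i\,\nabla\vartheta\cdot\nabla u+b|\theta|^2\rho\,u
$$
acts on $\G$-invariant functions. As $\rho$ is bounded, the $\Delta_\theta$ are nonnegative self-adjoint operators with the same domain as $\Delta$. They form an analytic family in the real coordinates of $\theta$. By \cite[Chapter VII]{Ka}, for small $\theta$ the spectrum near zero consists of one simple eigenvalue $\lambda(\theta)$. Both $\lambda(\theta)$ and its eigenfunction $u_\theta=1+v_\theta$, normalized by $\int v_\theta\,d\mu=0$, are analytic in $\theta$. Let $s(\theta)$ be the root of $s(1-s)=\lambda(\theta)$ near 1.

\begin{lemma}\label{eigen}
We have $u_\theta=1-b|\theta|^2U+O(|\theta|^3)$ in the graph norm of $\Delta$, and
$$
s(\theta)=1-b|\theta|^2+(\En-1)b^2|\theta|^4+O(|\theta|^5).
$$
\end{lemma}

\begin{proof}
The form $d\vartheta$ is coclosed and square integrable, so $\int\nabla\vartheta\cdot\nabla v_\theta\,d\mu=0$. Integrating the eigenvalue equation gives
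\begin{equation}\label{lam}
\lambda(\theta)=b|\theta|^2\Bigl(1+\frac1V\int\rho\,v_\theta\,d\mu\Bigr).
\end{equation}
The equation itself reads
$$
\Delta v_\theta=\bigl(\lambda(\theta)-b|\theta|^2\rho\bigr)(1+v_\theta)-2i\,\nabla\vartheta\cdot\nabla v_\theta.
$$
Starting from $v_\theta=O(|\theta|)$, it shows that $v_\theta=O(|\theta|^2)$. Used once more, it shows that $\Delta v_\theta=b|\theta|^2(1-\rho)+O(|\theta|^3)$. This proves the first claim. Now (\ref{lam}) gives $\lambda(\theta)=b|\theta|^2-\En b^2|\theta|^4+O(|\theta|^5)$. The second claim follows from $s=1-\lambda-\lambda^2+O(\lambda^3)$.
\end{proof}

\subsection{A generating series}

For $\Re(s)>1$ let
$$
D(z,s,\theta)=\sum_{\g\in\G_\infty\backslash\G}e^{i\vartheta(\g z)}\,\Im(\g z)^s.
$$
Since $F(z)\ll1+|\log y|$, we may differentiate termwise in $\theta$. The Taylor coefficient of $\theta^m\overline\theta^{\,n}$ is $i^{m+n}Q^{m,n}/(m!\,n!)$.

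\begin{lemma}\label{pole}
There is an analytic function $r(\theta)$ with $r(0)=1/V$ such that
$$
D(z,s,\theta)-\frac{r(\theta)\,u_\theta(z)}{s-s(\theta)}
$$
extends analytically to a neighborhood of $(s,\theta)=(1,0)$, locally uniformly in $z$.
\end{lemma}

\begin{proof}
Let $\eta(y)$ be smooth, equal to 0 for $y\leqslant1$ and to 1 for $y\geqslant2$. Let $h$ be the automorphic function equal to $\eta(y)e^{i\vartheta}y^s$ in the zone $y\geqslant1$ at $\infty$, and to zero elsewhere. Then $h_1=(\Delta_\theta-s(1-s))h$ is supported in a fixed compact set and is analytic in $(s,\theta)$.

For $\Re(s)>1$ the function $D-h$ is bounded and $(\Delta_\theta-s(1-s))D=0$. Hence
$$
D=h-\bigl(\Delta_\theta-s(1-s)\bigr)^{-1}h_1.
$$
Near $(1,0)$ the resolvent is the projection onto $u_\theta$ divided by $\lambda(\theta)-s(1-s)$, plus an analytic family of operators into the domain of $\Delta$. The graph norm controls local sup norms, so $D$ has the stated form. Finally $r(0)$ is the residue of $E(z,s)$ at $s=1$.
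\end{proof}

Take the coefficient of $\theta\overline\theta$ in Lemma \ref{pole} and use Lemma \ref{eigen}. For a constant $c_f$ independent of $z$ we obtain
\begin{equation}\label{q11}
Q^{1,1}(z,s)=\frac bV\Bigl(\frac1{(s-1)^2}+\frac{U(z)+c_f}{s-1}\Bigr)+O(1).
\end{equation}

\subsection{The moments}

Since $\En>0$, the next result contains Proposition \ref{kurt}.

\begin{prop}\label{kE}
The expansion in Proposition \ref{kurt} holds with $\kappa_\infty=2(\En-1)$.
\end{prop}

\begin{proof}
The function $e^{-i\vartheta}D$ is the Eisenstein series of the unitary character $\g\mapsto\exp(2i\,\Re(\theta\s{\g}{f}))$. Its constant term at $\infty$ is
$$
y^s+\sqrt\pi\,\frac{\G(s-1/2)}{\G(s)}\,Z(s,\theta)\,y^{1-s},\qquad
Z(s,\theta)=\sum_{a/c}\frac{e^{2i\,\Re(\theta F(a/c))}}{c^{2s}}.
$$
Here $a/c\in[0,1)$ is reduced and $N\mid c$. By Lemma \ref{pole}, near $(1,0)$ the series $Z(s,\theta)$ is $r_1(\theta)/(s-s(\theta))$ plus an analytic function, where $r_1$ is analytic and $r_1(0)\neq0$.

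By \cite{No}, for each $n\geqslant0$ there are a polynomial $\Pi_n$ and a $\delta>0$ such that
$$
\sum_{a/c,\ c\leqslant T}|F(a/c)|^{2n}=T^2\,\Pi_n(\log T)+O(T^{2-\delta}).
$$
Partial summation identifies the main term with the residue at $s=1$ of
$$
\frac{T^{2s}}{s}\sum_{a/c}\frac{|F(a/c)|^{2n}}{c^{2s}}.
$$
This Dirichlet series is $(-1)^n(n!)^2$ times the coefficient of $|\theta|^{2n}$ in $Z(s,\theta)$. So, up to a negative power of $T$, the mean $M_{2n}(T)$ is $(-1)^n(n!)^2$ times the coefficient of $|\theta|^{2n}$ in
$$
W(\theta)\,T^{2s(\theta)-2},\qquad W(\theta)=\frac{r_1(\theta)}{r_1(0)s(\theta)}=\sum_{j,k}W_{jk}\,\theta^j\overline\theta^{\,k}.
$$
Note that $W_{00}=1$. With $\Lambda=2b\log T$, Lemma \ref{eigen} gives
$$
T^{2s(\theta)-2}=1-\Lambda|\theta|^2+\bigl(\tfrac12\Lambda^2+(\En-1)b\Lambda\bigr)|\theta|^4+O_T(|\theta|^5).
$$
Up to negative powers of $T$ we therefore have
$$
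M_2=\Lambda-W_{11},\qquad M_4=2\Lambda^2-4W_{11}\Lambda+4(\En-1)b\Lambda+4W_{22}.
$$
Thus $M_4-2M_2^2=4(\En-1)b\Lambda+O(1)$. Dividing by $M_2^2$ completes the proof.
\end{proof}

\section{The local Green functions}

\subsection{The infinite place}

Define the function $K$ and the constants $A$, $B$ by the expansions at $s=1$
\begin{gather*}
E(z,s)=\frac1{V(s-1)}+K(z)+O(s-1),\\
V\phi_{\infty0}(s)=\frac1{s-1}+A+O(s-1),\qquad
\int\rho\,E(\cdot,s)\,d\mu=\frac1{s-1}+B+O(s-1).
\end{gather*}
Here $\phi_{\infty\ca}$ denotes an entry of the scattering matrix, with scaling matrices $\sigma_\ca$ as in \cite{Iw}. We have $\Delta K=-1/V$ and $\int K\rho\,d\mu=B$. The Fourier expansion of $E$ gives
\begin{equation}\label{Kexp}
K(\sigma_\ca z)=\delta_{\infty\ca}\,y+\frac{A_\ca-\log y}{V}+O(e^{-2\pi y})
\end{equation}
for constants $A_\ca$, with $A_0=A$.

\begin{lemma}\label{arch}
We have
\begin{gather}
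g_\infty(z,\infty)=\frac{2\pi}{V}\bigl(VK(z)-U(z)-B+\En\bigr),\label{gz}\\
g_\infty(0,\infty)=\frac{2\pi}{V}\bigl(A-2B+1+\En\bigr).\label{g0}
\end{gather}
\end{lemma}

\begin{proof}
The function $g_\infty(\cdot,\infty)$ is smooth on $X_\infty\setminus\{\infty\}$, where its image under $\Delta$ is $-2\pi\rho/V$. Near $\infty$ it is $2\pi y$ plus a smooth function of $e^{2\pi iz}$. By (\ref{Kexp}), the function $VK-(V/2\pi)g_\infty(\cdot,\infty)$ is therefore square integrable, and its image under $\Delta$ is $\rho-1$. So it differs from $U$ by a constant. Integrating against $\nu_\infty$ determines the constant and proves (\ref{gz}).

This also shows that
$$
U(\sigma_\ca z)=-\log y+U_\ca+O(e^{-2\pi y})
$$
for constants $U_\ca$. This expansion and (\ref{Kexp}) may be differentiated in $y$. The Fricke involution is a scaling matrix for the cusp 0. It preserves $\rho$, and hence $U$, so $U_0=U_\infty$.

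To find $U_\infty$, let $X(Y)$ be the surface with each cusp cut off at height $Y$. Green's formula gives
$$
\int_{X(Y)}E(z,s)\,d\mu=\frac{Y^{s-1}}{s-1}-\frac{Y^{-s}}{s}\sum_\ca\phi_{\infty\ca}(s),
$$
so $\int_{X(Y)}K\,d\mu=\log Y+o(1)$ as $Y\to\infty$. Hence
$$
\int_{X(Y)}(K\Delta U-U\Delta K)\,d\mu=B-\log Y+o(1).
$$
By Green's formula the left side is also the sum over the cusps of $\int_0^1(U\partial_yK-K\partial_yU)\,dx$ at height $Y$. The cusp $\infty$ contributes $-\log Y+U_\infty+1+o(1)$, and the others contribute $o(1)$. Thus $U_\infty=B-1$. Letting $z$ tend to the cusp 0 in (\ref{gz}) gives (\ref{g0}).
\end{proof}

\begin{prop}\label{ginf}
We have
$$
\psi\,g_\infty(0,\infty)=3\kappa_\infty-12\,\ell_f-6\sum_{p\mid N}\frac{p^2-3}{p^2-1}\log p.
$$
\end{prop}

\begin{proof}
The scattering entry is \cite[Chapter 11]{Iw}
$$
\phi_{\infty0}(s)=\sqrt\pi\,\frac{\G(s-1/2)\,\zeta(2s-1)}{\G(s)\,\zeta(2s)}\prod_{p\mid N}\frac{p^s-p^{1-s}}{p^{2s}-1}.
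$$
The Rankin--Selberg method gives
$$
\int y^2|f|^2E(z,s)\,d\mu=\frac{\G(s+1)}{(4\pi)^{s+1}}\cdot\frac{\zeta(s)\,L(\Sym^2f,s+1)}{\zeta(2s)\prod_{p\mid N}(1+p^{-s})}.
$$
Multiply each expression by $s-1$ and take the logarithmic derivative at $s=1$. We find
\begin{align*}
A&=2\gamma_0-2\log2-2\frac{\zeta'}{\zeta}(2)+\sum_{p\mid N}\frac{1+2p-p^2}{p^2-1}\log p,\\
B&=1-\log4\pi+\frac{L'}{L}(\Sym^2f,2)-2\frac{\zeta'}{\zeta}(2)+\sum_{p\mid N}\frac{\log p}{p+1}.
\end{align*}
Therefore
$$
A-2B=-2-2\ell_f-\sum_{p\mid N}\frac{p^2-3}{p^2-1}\log p.
$$
Insert this in (\ref{g0}), together with $2\pi/V=6/\psi$ and $\En=1+\kappa_\infty/2$.
\end{proof}

\subsection{The primes dividing the level}

Fix $p\mid N$. By \cite[VI.6.9]{DR}, the curve $X$ has a semistable model whose special fibre consists of two copies of $X_0(N/p)$. They cross at the points $e\in S_p$, with local equation $uv=p^{w_e}$. The cusps $\infty$ and $0$ reduce to smooth points on different components. So the skeleton has two vertices $v_\infty$ and $v_0$, joined by one edge of length $l_e=w_e\log p$ for each $e\in S_p$. Eichler's mass formula states that
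\begin{equation}\label{mass}
R:=\Bigl(\sum_e\frac1{w_e}\Bigr)^{-1}=\frac{12}{\psi}\cdot\frac{p+1}{p-1}.
\end{equation}

\begin{lemma}\label{measure}
The measure $\nu_p$ is supported on the skeleton and has no atoms. It is uniform on the edge $e$, which has mass
$$
m_e=\frac{R\,\varphi_p(e)^2}{w_e\,\mathbb E(\varphi_p^2)}.
$$
\end{lemma}

\begin{proof}
The class $\overline{\mathcal L}$ is pulled back from the quotient $A_f$ of $J$ attached to $f$. This quotient has purely toric reduction at $p$, so over $\C_p$ it is the quotient of a torus by a lattice. Let $\mathrm{val}$ be the map from the torus to a real vector space given by $-\log|\cdot|$ in each coordinate.

A symmetric line bundle on $A_f$ becomes trivial on the torus. Minus the logarithm of the canonical norm of a generator is a quadratic form in $\mathrm{val}$, up to an affine function; see \cite{Gu}. The form is positive definite for a polarization, and composing the polarization with a Hecke operator composes the form with that operator. Affine functions of $\mathrm{val}$ are harmonic and do not affect the curvature.

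The target of $\mathrm{val}$ is free of rank one over the Hecke field of $f$ tensored with $\R$. So the quadratic form of $\mathcal L$ is the square of a linear form $\tau$ with $\tau\circ T_r=a_r\tau$. We regard $\tau$ as a function on $X_p$, defined locally up to a constant. Then $\D\tau=0$ and $\nu_p=-\D(\tau^2)$.

A map from an open disc or annulus to $A_f$ lifts to the torus. It follows that $\tau$ is constant on each disc in the complement of the skeleton, and linear on each edge. Let $d_e$ be its increase along $e$ from $v_\infty$ to $v_0$. At each vertex the outgoing slopes of $\tau$ sum to zero, and hence so do those of $\tau^2$. Thus $\nu_p$ has no atoms, and it is uniform on $e$ with mass $2d_e^2/l_e$.

For a prime $r\nmid N$, the correspondence $T_r$ carries a path along $e$ to $r+1$ paths that cross the edges $e/C$ in the same direction. Therefore $\sum_Cd_{e/C}=a_rd_e$, which is (\ref{brandt}). So $d_e$ is a multiple of $\varphi_p(e)$, and the lemma follows because $\nu_p$ has total mass one.
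\end{proof}

\begin{prop}\label{gp}
Let $G$ be the Green function of $\nu_p$ on the skeleton with pole at $v_\infty$. Then
$$
G(v_0)=\frac1\psi\cdot\frac{p+1}{p-1}\,\kappa_p\log p,\qquad
G(v_\infty)-G(v_0)=\frac6\psi\cdot\frac{p+1}{p-1}\log p.
$$
In particular $g_p(0,\infty)$ is given by the first expression.
\end{prop}

\begin{proof}
Parametrize the edge $e$ by $t\in[0,1]$, from $v_\infty$ to $v_0$. By Lemma \ref{measure}, on this edge
$$
G=(1-t)\,G(v_\infty)+t\,G(v_0)-\tfrac12m_el_e\,t(1-t).
$$
The outgoing slope at $v_0$ is $(G(v_\infty)-G(v_0))/l_e-m_e/2$. These slopes sum to zero, so
$$
G(v_\infty)-G(v_0)=\tfrac12R\log p.
$$
The condition $\int G\,d\nu_p=0$ gives
$$
\frac{G(v_\infty)+G(v_0)}2=\frac1{12}\sum_em_e^2\,l_e=\frac{R\log p}{12}\cdot\frac{\mathbb E(\varphi_p^4)}{\mathbb E(\varphi_p^2)^2}.
$$
Hence $G(v_0)=R\kappa_p(\log p)/12$. Now use (\ref{mass}), and (iv) of section \ref{green} for the last statement.
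\end{proof}

\section{The height formula}

\begin{prop}\label{key}
For every $x\in X(\overline\Q)$ other than $\infty$,
$$
\mathfrak g(x,\infty)=\tfrac12\,\hh\bigl(e_f[x]\bigr)+\bigl([x],P_f\bigr)-\hh(P_f).
$$
\end{prop}

\begin{proof}
The bundles $\overline{\mathcal O}(x)$, $\overline{\mathcal O}(\infty)$ and $\overline L$ have the same curvatures $\nu_p$. Apply (i) of section \ref{green} to the section 1 of $\mathcal O(x)$ or $\mathcal O(\infty)$. The integrals vanish by the normalization of $g_p$, so
$$
\overline{\mathcal O}(x)\cdot\overline{\mathcal O}(\infty)=\mathfrak g(x,\infty),\qquad
\overline{\mathcal O}(x)\cdot\overline L=\tfrac12\,\hh\bigl(e_f[x]\bigr),\qquad
\overline{\mathcal O}(\infty)\cdot\overline L=0.
$$
The differences $\overline{\mathcal O}(x)-\overline L$ and $\overline{\mathcal O}(\infty)-\overline L$ have zero curvature everywhere. Their classes in $J(\overline\Q)\otimes\R$ are $[x]-P_f$ and $-P_f$. By (iii),
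$$
\mathfrak g(x,\infty)-\tfrac12\,\hh\bigl(e_f[x]\bigr)+\overline L\cdot\overline L=\bigl([x]-P_f,P_f\bigr).
$$
Proposition \ref{zero} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $x$ to be the cusp 0 in Proposition \ref{key}. The point $[0]$ is torsion by the Manin--Drinfeld theorem. The two cusps have distinct reductions at every $p\nmid N$, so (\ref{good}) gives
$$
\hh(P_f)+g_\infty(0,\infty)+\sum_{p\mid N}g_p(0,\infty)=0.
$$
Multiply by $\psi$ and insert Propositions \ref{ginf} and \ref{gp} to obtain (\ref{formula}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first two assertions hold because $\hh$ is positive definite on $J(\Q)\otimes\R$. For the last, use $\kappa_\infty>-2$, the Cauchy--Schwarz bound $\kappa_p\geqslant-2$, and
\[
6\,\frac{p^2-3}{p^2-1}+2\,\frac{p+1}{p-1}=8+\frac{4(p-2)}{p^2-1}<9.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{cm}]
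By (\ref{q11}) the limit exists and equals $2\pi(K-(U+c_f)/V)$. By (\ref{gz}) it differs from $g_\infty(\cdot,\infty)$ by a constant, which proves the continuity. Proposition \ref{key}, applied to $x$ and to the cusp 0, gives
$$
\mathfrak g(x,\infty)-\mathfrak g(0,\infty)=\tfrac12\,\hh\bigl(e_f[x]\bigr)+\bigl([x],P_f\bigr).
$$
The infinite place contributes the left side of the formula in the theorem. The $j$-invariant of $x$ is integral, so $x$ never reduces to a cusp. By (\ref{good}), the primes $p\nmid N$ contribute nothing.

Let $p\mid N$. The elliptic curve underlying $x$ has ordinary reduction above $p$. Its distinguished subgroup of order $p$ is the kernel of one of the two primes above $p$ in the quadratic field. This subgroup is multiplicative for half of the embeddings $H\to\C_p$ and \'etale for the other half. So $x$ reduces to a smooth point of each component equally often. By Proposition \ref{gp}, the prime $p$ contributes
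\[
\frac{G(v_\infty)+G(v_0)}2-G(v_0)=\frac3\psi\cdot\frac{p+1}{p-1}\log p.\qedhere
\]
\end{proof}

\section{Further examples}

Take $N=11$. The curve $X$ has genus one, so $P_f=0$ by (\ref{ell}). There are two supersingular points, with $w_e=2$ and $w_e=3$, and we may take $\varphi_{11}$ to have the values $2$ and $-3$ there. Then $\mathbb E(\varphi_{11}^2)=6$ and $\mathbb E(\varphi_{11}^4)=42$, so $\kappa_{11}=-11/6$. Theorem \ref{main} evaluates the correction to the fourth moment in closed form:
$$
\kappa_\infty=4\ell_f+\frac{27}{10}\log11.
$$
As a check on the local term, Proposition \ref{gp} gives $g_{11}(0,\infty)=-\frac{11}{60}\log11$. This agrees with the value $\frac52B_2(2/5)\log11$ of N\'eron's local height on a fibre of type $I_5$, where $B_2$ is the second Bernoulli polynomial.

\vskip .10in
Now take $N=37$. There are two newforms, $f_1$ and $f_2$. The first belongs to the curve $E_1:y^2+y=x^3-x$, whose rational points are generated by $P_0=(0,0)$. The second belongs to a curve $E_2$ of rank zero. Both parametrizations $\pi_1$, $\pi_2$ have degree two. There are three supersingular points, all with $w_e=1$. Any nonzero function of mean zero on three equally likely points has excess kurtosis $-3/2$. So for both forms (\ref{formula}) reads
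$$
38\,\hh(P_f)+3\kappa_\infty=12\,\ell_f+\frac{1727}{228}\log37.
$$

The map $\pi_1$ is the quotient by the Fricke involution. Hence $\pi_1^*(O)=(0)+(\infty)$ and $P_{f_1}=0$. For the other form it is known that $\pi_{1*}\pi_2^*(O)$ sums to $\pm6P_0$ on $E_1$; see \cite{MSD} and Stein's appendix to \cite{DDLR}. Thus $\pi_{1*}P_{f_2}=\pm3P_0$. Since $E_2$ has rank zero, $\hh(P_{f_2})=\frac92\,\hh(P_0)$, where $\hh(P_0)$ is the regulator of $E_1$. We conclude that
$$
171\,\hh(P_0)=12\,\ell_{f_2}+\frac{1727}{228}\log37-3\lim_{T\to\infty}\Bigl(\frac{M_4(T)}{M_2(T)^2}-2\Bigr)\log T,
$$
where the moments are those of the modular symbols of $E_2$.

\appendix
\section{Vanishing of the self-intersection}\label{app}

Let $\overline{\mathcal M}$ be an ample symmetric line bundle on $J$ with its canonical metric. For an irreducible subvariety $Y$ of $J$ over $\Q$, of dimension $d\geqslant1$, put
$$
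I(Y)=\bigl(\overline{\mathcal L}^{\,2}\cdot\overline{\mathcal M}^{\,d-1}\mid Y\bigr),
$$
and extend $I$ linearly to cycles. Proposition \ref{zero} is the case $Y=X$ of the following lemma.

\begin{lemma}
We have $I(Y)=0$ for every $Y$.
\end{lemma}

\begin{proof}
The algebra $\T\otimes\Q$ is a product of totally real fields, so $e_f$ is a limit of totally positive elements $t\in\T\otimes\Q$. Intersection numbers and curvature measures depend polynomially on $t$. By (i) and (ii) of section \ref{green} it follows that $I(Y)\geqslant0$. It also follows that, for $d\geqslant2$, the measures $c_1(\overline{\mathcal L})^2c_1(\overline{\mathcal M})^{d-2}$ on $Y_p$ are positive. Their total mass is $\mathcal L^2\cdot\mathcal M^{d-2}\cdot Y$, which is zero because the Hermitian form of $\mathcal L$ has rank one. So these measures vanish for all $p\leqslant\infty$.

We use descending induction on $d$. Multiplication by 2 on $J$ has degree $4^{\dim J}$, and it pulls back $\overline{\mathcal L}$ and $\overline{\mathcal M}$ to four times themselves. Hence $4^{\dim J+1}I(J)=4^{\dim J}I(J)$, and $I(J)=0$.

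Now let $Y\neq J$. Choose an irreducible $Y'\supset Y$ of dimension $d+1$. For large $n$ there is a section $h$ of $\mathcal M^n$ that vanishes on $Y$ but not on $Y'$. By (i) and the vanishing of the measures on $Y'$,
$$
I\bigl(\dv(h|_{Y'})\bigr)=n\,I(Y')=0.
$$
The cycle $\dv(h|_{Y'})$ is effective and has $Y$ as a component. Since $I$ is nonnegative on each component, $I(Y)=0$.
\end{proof}

\end{document}
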